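# Differential transcendence of arithmetic generating functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the coefficients of an automorphic L-function have a generating series satisfying an algebraic differential equation. Apart from the sequences $n^k\chi(n)$, this happens only for holomorphic modular forms and their derivatives and integrals. We also prove that $\sum q^{n^k}$ ($k\ge3$), $\sum\pi(n)q^n$ and $\sum p_nq^n$ satisfy no such equation, settling conjectures of Chowla–Chowla and of Pak. Under the Riemann hypothesis we prove the same for the Möbius, Liouville and Euler functions.

## 1. Introduction

A function or series $y$ is *differentially algebraic* (DA) if $P(y,y',\dots,y^{(r)})=0$ for some nonzero complex polynomial $P$. Allowing rational functions as coefficients gives the same class. Otherwise $y$ is *hypertranscendental*.

Bézivin [Bé] and Bell, Bruin and Coons [BBC] classified the multiplicative sequences for which $F(q)=\sum a_nq^n$ satisfies a *linear* differential equation over $\mathbb C(q)$. Either $a_n$ is eventually zero, or $a_n=n^k\chi(n)$ with $k\in\mathbb Z$ and $\chi$ periodic. Bell and Smertnig [BS] recently treated Mahler equations.

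Nonlinear equations have more solutions, since $\sum q^{n^2}$ and all classical modular forms are DA. These have natural boundaries, so counting singularities no longer helps. The gap theorem of Lipshitz and Rubel [LR] does not reach exponents of polynomial growth.

Chowla and Chowla [CC] conjectured that $\sum q^{n^k}$ for $k\ge3$, and $\sum n^aq^n/(1-q^n)$ for even $a$, are hypertranscendental. Pak [Pa, §2.1] conjectured this for $\sum q^{n^3}$, $\sum\pi(n)q^n$ and $\sum p_nq^n$, where $p_n$ is the $n$th prime, and called these problems "unapproachable with existing tools". To my knowledge, only linear differential equations had been excluded for these series (see [BBC, FGS]).

We prove all of these conjectures.

**Theorem A.** Let $\Pi$ be an isobaric automorphic representation of $\mathrm{GL}_d$ over $\mathbb Q$, not necessarily unitary, with finite L-function $\sum a_nn^{-s}$. Then $\sum a_nq^n$ is DA if and only if, for some $k\in\mathbb Z$, either

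1. $d=1$ and $a_n=n^k\chi(n)$ for a Dirichlet character $\chi$, or
2. $d=2$ and $a_n=n^kc(n)$, where $c(n)$ are the Fourier coefficients of a holomorphic newform or Eisenstein series of positive integral weight ($E_2$ included).

**Theorem B.** Let $\chi$ be a primitive Dirichlet character, $a\in\mathbb C$ and $k\ge2$ an integer. Then $\sum_{n\geq1}\chi(n)n^aq^{n^k}$ is DA if and only if $k=2$, $a\in\mathbb Z$ and $\chi(-1)=(-1)^a$.

**Theorem C.** The following series are hypertranscendental:

1. $\sum_pq^p$, $\sum\pi(n)q^n$, $\sum\omega(n)q^n$ and $\sum\Omega(n)q^n$;
2. $\sum a_nq^n$, if $a_n$ is multiplicative, $a_p=z\notin\mathbb Z$ for all primes $p$, and $|a_{p^j}|\le Cj^C$;
3. $\sum p_nq^n$.

**Theorem D.** Assume the Riemann hypothesis. Then $\sum a_nq^n$ is hypertranscendental when $a_n$ is $\mu(n)$, $\lambda(n)$, $\varphi(n)$, $\Lambda(n)$, $\mu(n)^2$ or $2^{\omega(n)}$.

Theorems A–C are unconditional. Theorem A shows that $\sum n^aq^n/(1-q^n)$ is DA exactly when $a$ is an odd integer. We do not classify all multiplicative sequences with DA generating series.

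## 2. Tools

We use the standard closure of DA functions under field operations, differentiation, integration and composition. Write
$$f(t)=\sum a_ne^{-nt},\qquad D(s)=\sum a_nn^{-s}.$$
Then $F$ is DA if and only if $f$ is, and for large $c$,
$$f(t)=\frac1{2\pi i}\int_{(c)}\Gamma(s)D(s)t^{-s}\,ds.\tag{1}$$

Every DA element $y$ satisfies a homogeneous equation: if $y\ne0$, clear denominators in an equation for $y'/y$. A *minimal equation* of $y$ is a nonzero homogeneous $P\in\mathbb C[Y_0,\dots,Y_r]$ vanishing at $y$, of least order $r$ and then of least degree. By minimality, the linearization
$$L_y=\sum_j\frac{\partial P}{\partial Y_j}(y)\,\partial^j$$
has order exactly $r$.

Let $\Sigma$ be an open sector on the Riemann surface of the logarithm. A function is *moderate on $\Sigma$* if, on each closed subsector, it is holomorphic and of polynomial growth for large $|z|$. These functions form a differential domain $\mathcal M(\Sigma)$. Call $\Sigma$ *wide* if its opening exceeds $\pi$.

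**Lemma 1.** (a) If $\Sigma$ is wide and $g\in\mathcal M(\Sigma)$ decays exponentially on a ray in $\Sigma$, then $g=0$.

(b) If $g$ is holomorphic of polynomial growth on a closed half-plane and decays exponentially on a boundary half-line, then $g=0$.

*Proof.* Both are classical. For (a), take a closed subsector of opening $\pi/\kappa$, with $\kappa<1$, having the ray in its interior. In the variable $w=z^\kappa$, some $w^{-N}g$ is bounded on a half-plane and decays superexponentially on a ray transverse to the boundary. It vanishes by Phragmén–Lindelöf. In (b), the logarithmic integral of $g$ along the boundary is $-\infty$. ∎

Let $\Sigma\supset\mathbb R_+$ be wide. Consider exponents $\omega$ in a cone $\{0\}\cup\{|\arg\omega|\le\pi/2-\varepsilon\}$, finitely many in each disc, and terms $y_\omega=g_\omega e^{-\omega z}$ with $g_\omega\in\mathcal M(\Sigma)$. Write $y\approx\sum y_\omega$ if $y$ is holomorphic on a sector around $\mathbb R_+$ and there, for every $B$ and all sufficiently large $R$,
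$$y-\sum_{|\omega|\le R}y_\omega=O(e^{-B|z|}).$$
Order the exponents lexicographically by real and imaginary part. Let $\tilde y=\sum g_\omega X^\omega$ be the associated formal series, with $(X^\omega)'=-\omega X^\omega$.

**Lemma 2.** Suppose $y\approx\sum y_\omega$.

(a) A differential polynomial over $\mathcal M(\Sigma)$ that vanishes at $y$ vanishes at $\tilde y$.

If $y$ is DA, then also:

(b) $g_0$ is DA, and the $\omega$ with $g_\omega\ne0$ span a finite-dimensional $\mathbb Q$-space.

(c) There is a linear differential operator $L$ such that, for all but finitely many of these $\omega$, we have $Ly_\omega\ne0$, and both $Ly_\omega$ and the coefficients of $L$ lie in the differential field generated over $\mathbb C$ by the $y_{\omega'}$ with $\omega'<\omega$.

*Proof.* (a) Suppose $Q(y)=0$ but $Q(\tilde y)=\sum h_\omega X^\omega\ne0$. Choose a small $\eta$ for which the numbers $\operatorname{Re}(\omega e^{i\eta})$ are distinct. Among the $\omega$ with $h_\omega\ne0$, take the one minimizing this number. Then $h_\omega$ decays exponentially on $\arg z=\eta$, contradicting Lemma 1. The same argument shows that the nonzero $y_\omega$ are linearly independent.

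(b), (c) We follow Ostrowski's argument for Dirichlet series [Os]. By (a), $\tilde y$ has a minimal equation $P$. The constant term of $P(\tilde y)$ gives $P(g_0)=0$. Let $X^{\omega_0}L_0$ be the lowest term of $L_{\tilde y}$. For $\omega>\omega_0$, Taylor's formula at the truncation $\tilde y_{<\omega}$ gives
$$0=P(\tilde y_{<\omega})+X^{\omega_0}L_0(g_\omega X^\omega)+(\text{exponents}>\omega_0+\omega).$$
The operator $L=e^{-\omega_0z}L_0$ kills at most $r$ of the nonzero $y_\omega$. Comparing coefficients of $X^{\omega_0+\omega}$ proves (c). It also shows that, with finitely many exceptions, $\omega_0+\omega$ is a sum of exponents of $\tilde y$ smaller than $\omega$. Induction gives (b). ∎

**Lemma 3.** Let $\hat y$ lie in $u^{-a}\mathbb C[[1/u]]$ or in $\mathbb C[\log u]((1/u))$, with minimal equation $P$. Let $y_1,y_2$ solve $P=0$ on a horizontal half-line, both asymptotic to $\hat y$ with all derivatives. If $y_1-y_2$ and its derivatives are $O(\exp(-ce^{|u|}))$ with $c>0$, then $y_1=y_2$ for large $|u|$.

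*Proof.* Put $w=y_1-y_2$. Integrating the linearization of $P$ from $y_2$ to $y_1$ gives $\sum_{j\le r}h_jw^{(j)}=0$, with $h_j\sim(\partial P/\partial Y_j)(\hat y)$. Since $P$ is homogeneous and minimal, $h_r$ has a nonzero leading term $c'u^b(\log u)^l$. Hence $h_j/h_r=O(|u|^C)$. If $r=0$ we are done. Otherwise Gronwall's inequality bounds a nonzero vector $(w,\dots,w^{(r-1)})$ below by $\exp(-|u|^{C'})$ for large $|u|$. ∎

## 3. Functional equations

Say that $D$ has a *functional equation of degree $d$* if it converges somewhere, continues meromorphically with finitely many poles and polynomial growth in vertical strips, and for large $\operatorname{Re}s$ satisfies
$$D(-s)=\Theta(s)D^*(s)\prod_{j=1}^d\Gamma(s+\nu_j),\tag{2}$$
where
$$\Theta(s)=\prod_{j=1}^d\sin\tfrac\pi2(s+\beta_j),\qquad D^*(s)=\sum b_n(\kappa n)^{-s}.$$
Here $\kappa>0$ and $\nu_j,\beta_j\in\mathbb C$.

**Proposition 4.** Suppose (2) holds and $f$ is DA.

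1. If $d\ge3$, the numbers $n^{1/(d-1)}$ with $b_n\ne0$ span a finite-dimensional $\mathbb Q$-space.
2. If $d=2$ and $b_n\neq0$ infinitely often, then $\Theta$ vanishes on $\mathbb Z$.

*Proof.* Put $m=d-1$, $t=z^{-m}$ and $h(s)=\prod_j\Gamma(s+\nu_j)/\Gamma(s+1)$. Fix a large half-integer $c$.

**Step 1: the kernel.** Define
$$W(w)=\frac1{2\pi i}\int_{(c)}h(s)(w/m)^{-ms}\,ds.$$
This is nonzero by Mellin inversion. We claim that $e^wW(w)$ is moderate on $|\arg w|<\pi$.

Choose $N$ large. By Stirling's formula, $\rho(s)=h(s/m)m^s/\Gamma(s+N)$ is holomorphic and $O(|s|^{-2})$ on $|\arg(s-c_\varepsilon)|\le\pi-\varepsilon$, for each $\varepsilon>0$ and suitable $c_\varepsilon$. Bending the Laplace inversion contour to the boundary of this region gives
$$\rho(s)=\int_0^\infty k(x)e^{-sx}dx,$$
where $k$ is holomorphic on $|\arg x|<\pi/2$ and is $O(e^{C|x|})$ on closed subsectors. Hence, for $w>0$,
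$$mW(w)=\int_0^\infty k(x)(we^x)^Ne^{-we^x}dx=w^Ne^{-w}\int_0^\infty k(\log(1+v))(1+v)^{N-1}e^{-wv}dv.$$
For $\operatorname{Re}v>0$ we have $|\arg\log(1+v)|\le|\arg v|$. So the factor multiplying $e^{-wv}$ has polynomial growth on closed subsectors of $|\arg v|<\pi/2$. Rotating the ray of integration proves the claim.

**Step 2: the expansion.** Put
$$I[T](z)=\frac1{2\pi i}\int_{(c)}h(s)T(s)D^*(s)z^{-ms}\,ds.$$
If $T(c+iy)=O(e^{-\eta_\pm|y|})$ as $y\to\pm\infty$, Stirling's formula shows that $I[T]$ is moderate on
$$-\frac\pi2-\frac{\eta_-}m<\arg z<\frac\pi2+\frac{\eta_+}m.\tag{3}$$
Shift the contour in (1) to $\operatorname{Re}s=-c$ and use (2). This gives
$$f=R-\pi I[\Theta/\sin\pi s],$$
where $R$ is a finite linear combination of terms $z^b(\log z)^j$.

The function $\Theta$ is a combination of exponentials $e^{i\theta s}$, with $\theta\in\frac\pi2\mathbb Z$ and $|\theta|\le\pi d/2$. Both extreme frequencies occur. Use
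$$e^{i\theta s}-e^{i(\theta-2\pi)s}=2ie^{i(\theta-\pi)s}\sin\pi s$$
to move all frequencies into $(-\pi,\pi]$. We obtain
$$\frac{\Theta(s)}{\sin\pi s}=T_1(s)+\sum_{|\theta|\le\pi(m-1)/2}\gamma_\theta e^{i\theta s},$$
where $T_1(s)\sin\pi s$ has frequencies in $[-\pi/2,\pi]$, and $\gamma_\theta\ne0$ for $\theta=-\pi(m-1)/2$. Therefore
$$f=(R-\pi I[T_1])-\pi\sum_{\theta,n}\gamma_\theta b_nW(\omega_{\theta,n}z),\qquad\omega_{\theta,n}=m(\kappa n)^{1/m}e^{-i\theta/m}.\tag{4}$$

The $\omega_{\theta,n}$ are distinct, with $|\arg\omega_{\theta,n}|\le\frac\pi2-\frac\pi{2m}$, and the $b_n$ have polynomial growth. By Step 1 and (3), equation (4) is an expansion as in Lemma 2 on the wide sector $-\frac\pi2<\arg z<\frac\pi2+\frac\pi{2m}$. Lemma 2(b) proves assertion 1.

From now on let $d=2$, and put $\psi=I[1]=\sum b_nW(\kappa nz)$. By Lemma 2(b), $I[T_1]$ is DA. By (4), so is $\psi$.

**Step 3: some $\nu_j$ is an integer.** The recurrence for $h$ gives
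$$(w\partial_w-\nu_1)(w\partial_w-\nu_2)W+w^2\partial_wW=0.$$
Suppose $\nu_1,\nu_2\notin\mathbb Z$. Then this confluent hypergeometric equation is irreducible and its differential Galois group contains $\mathrm{SL}_2$ [Ka, 3.2.1, 3.6].

We use the Goursat–Kolchin–Ribet criterion [Ka, 1.8.2]. Suppose finitely many rank-two equations have groups containing $\mathrm{SL}_2$, and none is a rank-one twist of another or of its dual. Then their joint Galois group contains the product of the groups $\mathrm{SL}_2$.

The criterion applies to the equations of the $W(\kappa nz)$. Indeed, their exponential parts at infinity differ by $\pm\kappa nz$, and this difference is preserved by twisting and duality.

So a copy of $\mathrm{SL}_2$ acts in the standard way on the solutions of the $n$th equation and fixes the solutions of all earlier ones. Apply Lemma 2(c) to $\psi$. For large $n$ with $b_n\ne0$, the operator $L$ commutes with this $\mathrm{SL}_2$ and sends $W(\kappa nz)$ to a nonzero invariant. No quotient of the standard representation has a nonzero invariant, so this is a contradiction.

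**Step 4: the Stokes jump.** Differentiating $f$ raises each $\nu_j$ by one and replaces $\Theta(s)$ by $\Theta(s+1)$. We may thus assume that $\nu_1$ is a positive integer. Then $W(w)$ is $w^{\nu_2}e^{-w}$ times a polynomial.

Write $T_1=(c_0+c_1e^{i\pi s})/\sin\pi s$. Then $\Theta(j)=c_0+(-1)^jc_1$ for $j\in\mathbb Z$. Suppose $(c_0,c_1)\ne(0,0)$.

- If $c_1\ne0$, put $y_\pm=I[(c_0+c_1e^{\pm i\pi s})/\sin\pi s]$.
- If $c_1=0$, put $y_\pm(z)=I[T_1](ze^{\mp i\pi})=I[c_0e^{\pm i\pi s}/\sin\pi s](z)$.

In both cases $y_+$ is DA and $y_+=y_-+c'\psi$ with $c'\ne0$. By (3), each $y_\pm$ is moderate on a wide sector containing $\mathbb R_+$.

Let $\mathcal R=\mathbb C[z^{\pm1},z^{\nu_2}]$, and let $J\subset\mathcal R\{Y\}$ be the ideal of differential polynomials vanishing at $y_+$. For any $Q\in\mathcal R\{Y\}$, the difference $Q(y_+)-Q(y_-)$ decays exponentially on $\mathbb R_+$. By Lemma 1, $J$ is also the ideal of $y_-$.

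Let $\Psi\in X\mathcal R[[X]]$ be the formal series of $c'\psi$, with $X$ standing for $e^{-\kappa z}$. By Lemma 2(a), the substitution $Y\mapsto Y+\Psi$ maps $J$ into $J[[X]]$. It therefore maps $J[[X]]$ into itself and can be iterated.

If $P$ is a minimal equation of $y_-$, it follows that $P(y_-+l\Psi)=0$ for every positive integer $l$. The coefficient of $l$ in this polynomial identity is $L_{y_-}\Psi=0$. So the nonzero operator $L_{y_-}$ kills every $W(\kappa nz)$ with $b_n\ne0$. These are infinitely many linearly independent functions, a contradiction. ∎

Step 4 is an elementary form of Écalle's bridge equation. Expansions like (4) for Lambert and partial theta series appear in [DK, HLSS].

**Corollary 5.** Suppose (2) holds with $d\ge3$. Suppose $\sum b_nn^{-s}$ is a nonzero multiple of an Euler product $\prod_pQ_p(p^{-s})^{-1}$, where the $Q_p$ are polynomials with $Q_p(0)=1$, and $\deg Q_p=d$ for infinitely many $p$. Then $f$ is hypertranscendental.

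*Proof.* Since $d-1\nmid d$, such a $Q_p(X)$ is not a polynomial in $X^{d-1}$. Hence $b_{p^j}\ne0$ for some $j$ not divisible by $d-1$. The resulting radicals $p^{j/(d-1)}$, one for each such $p$, are linearly independent over $\mathbb Q$ [Bes]. Apply Proposition 4. ∎

**Proof of Theorem B.** Let $\chi(-1)=(-1)^\ell$ with $\ell\in\{0,1\}$. Here $D(s)=L(ks-a,\chi)$. Up to a constant and an exponential factor, $D(-s)$ equals
$$\Gamma(ks+a+1)\,\sin\tfrac\pi2(ks+a-\ell)\,L(ks+a+1,\bar\chi).$$
The multiplication formulas for $\Gamma$ and $\sin$ put this in the form (2) with $d=k$. Corollary 5 settles $k\ge3$.

For $k=2$, Proposition 4 forces $a-\ell\in2\mathbb Z$. Conversely, in that case the series comes from the theta series $\sum\chi(n)n^\ell q^{n^2}$ by applying an integer power of $q\,d/dq$, so it is DA. ∎

**Proof of Theorem A.** The listed series are DA. Indeed, $\sum\chi(n)q^n$ is rational, modular forms are algebraic over $\mathbb C(E_4,E_6)$, and $\mathbb C[E_2,E_4,E_6]$ is closed under $q\,d/dq$.

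Conversely, suppose $f$ is DA. By Godement–Jacquet [GJ], $D$ has a functional equation (2) of degree $d$, and almost all Euler factors of the dual have degree $d$. A character $\mathrm{sgn}^\ell|\cdot|^\alpha$ in the archimedean parameter contributes $\sin\frac\pi2(s-\alpha-\ell)$ to $\Theta$. An irreducible two-dimensional summand with factor $\Gamma_{\mathbb C}(s+\alpha)$ contributes $\sin\pi(s-\alpha)$. Corollary 5 gives $d\le2$.

*The case $d=2$.* By Proposition 4, $\Theta$ vanishes on $\mathbb Z$. We use the classical dictionary [Ge].

If the archimedean parameter is irreducible, then $\alpha\in\mathbb Z$ and $D(s)=L(s+\alpha,g)$ for a holomorphic newform $g$ of weight at least two.

Otherwise $\alpha_1,\alpha_2\in\mathbb Z$ and $\alpha_1+\ell_1\not\equiv\alpha_2+\ell_2\pmod 2$. If $\Pi$ is cuspidal, then $\Pi_\infty$ is generic and unitary up to twist, so $|\alpha_1-\alpha_2|<1$. Thus $\alpha_1=\alpha_2$ and $\ell_1\ne\ell_2$, which is the case of weight one.

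If $\Pi$ is not cuspidal, then $D(s)=L(s+\alpha_1,\chi_1)L(s+\alpha_2,\chi_2)$, with $\chi_1\chi_2(-1)=(-1)^w$ for $w=|\alpha_1-\alpha_2|+1$. This is an integer shift of the L-function of an Eisenstein series of weight $w$.

*The case $d=1$.* Here $a_n=\chi(n)n^a$ with $\chi$ primitive modulo $N$. Suppose $a\notin\mathbb Z$. After differentiating, we may assume $\operatorname{Re}a>0$. Poisson summation gives
$$f(t)=c\sum_{j\in\mathbb Z}\bar\chi(j)(t-2\pi ij/N)^{-a-1},\qquad c\ne0.$$
Let $v_j$ be the $j$th term multiplied by $e^{-2\pi ia}-1$. By analytic continuation, $f+\sum_{j\in J}v_j$ satisfies a minimal equation $P$ of $f$ for every finite set $J$.

Let $\delta=\deg P$. By inclusion–exclusion, the polarization of $P$ vanishes at $(v_{j_1},\dots,v_{j_\delta})$ whenever the indices are distinct. But a nonzero linear differential operator kills only finitely many nonzero $v_j$. We can therefore choose distinct indices one at a time while keeping the remaining multilinear form nonzero. This is a contradiction. ∎

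**Further consequences.** Apply Corollary 5 to $\zeta(ks)\zeta(s+1)$ and Proposition 4 to $\zeta(s-1)\zeta(s+1)$, and exponentiate. This shows that the generating functions of partitions into $k$th powers ($k\ge2$) and of plane partitions are hypertranscendental. Likewise, the series $\sum_{\mathfrak a}q^{N\mathfrak a}$ over the nonzero ideals of a number field is DA exactly when the field is $\mathbb Q$ or imaginary quadratic.

## 4. Branch points

Call a Dirichlet series *tame* if:

- it converges absolutely for $\operatorname{Re}s>1$;
- it is holomorphic at every $1+iy$ with $y\ne0$;
- it and each of its derivatives have polynomial growth on $\operatorname{Re}s\ge1$, $|s-1|\ge1$.

**Proposition 6.** Let $D$ and $D_1\ne0$ be tame. Suppose that near $s=1$ either

(i) $D=D_1=(s-1)^{-z}G$, with $z\notin\mathbb Z$ and $G$ holomorphic, or

(ii) $D=D_1\log(s-1)+G$, with $D_1$ and $G$ meromorphic.

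Then $f$ is hypertranscendental.

*Proof.* Put $u=\log(1/t)$ and take $N$ large. By (1),
$$\partial_u^N(tf)=\frac1{2\pi i}\int_{-i\infty}^{i\infty}\xi^N\Gamma(1+\xi)D(1+\xi)e^{\xi u}\,d\xi.\tag{5}$$
Let $B(\xi)=\xi^N\Gamma(1+\xi)D_1(1+\xi)$. Near $0$, write $B=\xi^{a-1}\sum\beta_k\xi^k$ with $\beta_0\ne0$ and $\operatorname{Re}a>1$. Define
$$y_\pm(u)=\int_0^{\pm i\infty}B(\xi)e^{\xi u}d\xi,\qquad\hat y=\sum_k\beta_k\Gamma(a+k)(-u)^{-a-k}.$$

By tameness, these Fourier integrals and their derivatives may be expanded term by term at the singularity $\xi=0$ [Er, §2.8]. As $u\to-\infty$, this gives $y_\pm\sim\hat y$.

As $u\to+\infty$, a term $\xi^{b-1}$ in (5) contributes $\pi^{-1}\sin(\pi b)\Gamma(b)u^{-b}$. Differentiating in $b$, a term $\xi^{b-1}\log\xi$ with $b$ a positive integer contributes $\Gamma(b)(-u)^{-b}$. In both cases (i) and (ii), therefore, (5) is asymptotic to a nonzero multiple of $\hat y$.

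Suppose $f$ is DA. Then $\hat y$ has a minimal equation $P$, of degree $\delta$ say. We have
$$P(y_\pm)=\int_0^{\pm i\infty}C(\xi)e^{\xi u}d\xi,$$
where $C$ is a linear combination of $\delta$-fold convolutions of the functions $\xi^jB(\xi)$, taken along $[0,\xi]$. The function $C$ is holomorphic on $\operatorname{Re}\xi>0$ and continuous on the closure.

Near $0$, $C$ is $\xi^{\delta a-1}$ times a convergent series. By the beta integral, the coefficients of this series are those of $P(\hat y)$ divided by gamma values. So $C=0$, and $P(y_+)=P(y_-)=0$.

Let $f_1$ be the exponential series attached to $D_1$. Then
$$y_+-y_-=2\pi i\,\partial_u^N(tf_1(t)).$$
This is a nonzero analytic function. It and its derivatives are $O(\exp(-e^{|u|}/2))$ as $u\to-\infty$. This contradicts Lemma 3. ∎

**Proof of Theorem C(1) and (2).** The classical zero-free region and the bounds for $\zeta^{\pm1}$ in it [Ti, Ch. 3] show that $\log\zeta$ and $\zeta^z$ are tame.

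The series $\sum_pp^{-s}$ and $\sum_{p,j}p^{-js}$ differ from $\log\zeta(s)$ by series converging absolutely for $\operatorname{Re}s>1/2$. So (ii) applies to the primes with $D_1=-1$, and to $\omega$ and $\Omega$ with $D_1=-\zeta$. Also $\sum\pi(n)q^n=(1-q)^{-1}\sum_pq^p$.

In part (2), $D=\zeta^zG$ with $G$ a Dirichlet series converging absolutely for $\operatorname{Re}s>1/2$. So (i) applies. ∎

## 5. The $n$th prime

We prove Theorem C(3), again by constructing two solutions that contradict Lemma 3.

**The formal series.** Let $\hat v=u+\log u+\cdots\in\mathbb C[\log u]((1/u))$ be the formal inverse of
$$u=v-\log v+\log\sum_{k\ge0}k!\,v^{-k}.\tag{6}$$
Let $V$ be the inverse of $\operatorname{li}:(1,\infty)\to\mathbb R$. Then $V'=\log V$, and $\log V(e^u)\sim\hat v$ as $u\to+\infty$. The prime number theorem gives $p_n=V(n)+O(n/\log^An)$ for every $A$.

Put $K(w)=e^{w-e^w}$ and $t=e^{-u}$. Replacing the sum by an integral and integrating by parts, we get
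$$t^2\sum p_ne^{-nt}=\int_{\mathbb R}K(x-u)\log V(e^x)\,dx+O(|u|^{-A})$$
as $\operatorname{Re}u\to+\infty$, uniformly for $|\operatorname{Im}u|\le1$. Since $\int K(w)w^kdw=\Gamma^{(k)}(1)$, the left side is asymptotic to
$$\hat y=\sum_{k\ge0}\frac{\Gamma^{(k)}(1)}{k!}\,\hat v^{(k)}.$$
Suppose $\sum p_nq^n$ is DA. Then $\hat y$ has a minimal equation $P$.

**An analytic realization of $\hat v$.** On $\mathbb C\setminus[0,\infty)$ put
$$S(v)=\int_0^\infty\frac{e^{-x}}{v-x}dx,\qquad E(v)=vS(v),\qquad E_N(v)=\sum_{k<N}k!\,v^{-k}.$$
Rotating the ray of integration by $\pm\pi/4$ gives
$$|E|\le2,\qquad|E-E_N|\le C^NN!\,|v|^{-N}\quad(N\ge1).\tag{7}$$

The function $S$ takes no value in $[0,\infty)$. Put $U(v)=v+\log S(v)$, with $-2\pi<\arg S<0$. Then $U$ has the expansion (6). From $S'=1/v-S$ we get $U'=1/E\ne0$, and $e^{U(v)}-\log(-v)$ is entire. We construct an inverse $v(u)$ of $U$ on three overlapping regions.

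1. *The half-plane $\operatorname{Im}u>0$.* We have $\operatorname{Im}U(v)<\operatorname{Im}v$, and $U(v)\sim v$ at infinity. So $U$ is proper over this half-plane, hence a covering, and has a holomorphic inverse there.
2. *A half-strip $\operatorname{Re}u<-R$, $|\operatorname{Im}u|<2\pi$.* Since $U'\to1$, the map $U$ is injective on a far left half-plane, and its image contains such a half-strip. This inverse agrees with the first.
3. *A strip $|\operatorname{Im}u+\pi|<\varepsilon$.* The map $U$ sends $(-\infty,0)$ bijectively onto the line $\operatorname{Im}u=-\pi$, and its inverse there continues the second one. Moreover, $\exp(e^{U(v)})$ is a local coordinate at $v=0$. So $v(u)$ continues to $\operatorname{Re}u\gg0$, $|\operatorname{Im}u+\pi|<1$, and tends to $0$ there. By compactness it continues to a full strip, with $\varepsilon<1$.

Define
$$y_i(u)=\int_{\operatorname{Im}x=\theta}K(x-u)v(x)\,dx,\qquad|\operatorname{Im}u-\theta|<\pi/2,$$
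using $\theta>0$ for $y_1$ and $|\theta+\pi|<\varepsilon$ for $y_2$. By Cauchy's theorem, $y_1$ is well defined on $\operatorname{Im}u>-\pi/2$, and $y_2$ on $|\operatorname{Im}u+\pi|<\pi/2+\varepsilon$.

In closed horizontal substrips, both are asymptotic to $\hat y$ as $\operatorname{Re}u\to-\infty$, with the same branch of $\log u$. As $\operatorname{Re}u\to+\infty$, we have $y_1\sim\hat y$ but $y_2\to0$. Hence $y_1\ne y_2$.

For $u$ in the common strip, the parts of the two contours with $\operatorname{Re}x<-R-1$ can be replaced by a vertical segment joining them. On the remaining contour $\operatorname{Re}x$ is bounded below. Thus, in closed substrips,
$$y_1-y_2=O(\exp(-ce^{|u|}))\qquad(\operatorname{Re}u\to-\infty).\tag{8}$$

**Both functions satisfy $P$.** Let $\operatorname{Im}u=1$, $w\in\mathbb R$, $N\ge1$ and $M=N+|w|$. We claim that there are functions $c_k(w)$ such that
$$\Big|v(u+w)-v(u)-\sum_{0\le k<N}c_k(w)v(u)^{-k}\Big|\le(CM)^{N+1}|v(u)|^{-N}.\tag{9}$$

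For $|x|\ge2N$ we have $|E_N(x)|\le2$ and $E_N'(x)=O(|x|^{-2})$, uniformly in $N$. Let $\Phi_w$ be the time-$w$ flow of $x'=E_N(x)$. Then $\Phi_w(x)-x$ is holomorphic and bounded by $2M$ on $|x|\ge4M$. For $k<N$, its coefficient $c_k(w)$ of $x^{-k}$ does not depend on $N$, and $|c_k(w)|\le2M(4M)^k$.

If $|v(u)|\ge8M$, compare this flow with $v'=E(v)$ using (7) and Gronwall's inequality, and bound the Laurent tail by Cauchy's estimates. This gives (9). If $|v(u)|<8M$, then (9) follows from $|v(u+w)-v(u)|\le2|w|$ and the bounds on $c_k$. This proves the claim.

Integrate (9) against $K^{(j)}(w)=O(e^{-|w|})$. Each $y_1^{(j)}(u)/v(u)$ then has an expansion in powers of $1/v(u)$ whose $N$th remainder is at most $C^NN!\,|v(u)|^{-N}$. This Gevrey property is preserved by sums and products, so it holds for $P(y_1)/v^{\deg P}$.

Since $P(\hat y)=0$, all coefficients of the last expansion vanish. Taking $N$ to be a small multiple of $|v(u)|$ shows that $P(y_1)$ decays exponentially on $\operatorname{Im}u=1$ as $\operatorname{Re}u\to+\infty$. It has polynomial growth on $\operatorname{Im}u\ge1$. Lemma 1(b) gives $P(y_1)=0$.

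As a function of $t=e^{-u}$, $P(y_2)$ is moderate on a sector of opening $\pi+2\varepsilon$. By (8) it decays exponentially on a ray in that sector. Lemma 1(a) gives $P(y_2)=0$. Now Lemma 3 and (8) give $y_1=y_2$, a contradiction. ∎

## 6. Proof of Theorem D

Assume the Riemann hypothesis. The six Dirichlet series are
$$\frac1{\zeta(s)},\quad\frac{\zeta(2s)}{\zeta(s)},\quad\frac{\zeta(s-1)}{\zeta(s)},\quad-\frac{\zeta'(s)}{\zeta(s)},\quad\frac{\zeta(s)}{\zeta(2s)},\quad\frac{\zeta(s)^2}{\zeta(2s)}.$$
Put $\sigma=1/2$ for the first four and $\sigma=1/4$ for the last two. Then $M(s)=\Gamma(s)D(s)$ has non-real poles, all on $\operatorname{Re}s=\sigma$. With $u=\log(1/t)$, define
$$\alpha(u)=\frac1{2\pi i}\Big(\int_{(\varepsilon)}-\int_{(-\varepsilon)}\Big)M(\sigma+\xi)e^{\xi u}d\xi,\qquad A=t^{-\sigma}\alpha,\qquad H=f-A.$$
The integral is independent of $\varepsilon\in(0,1/8]$. Hence $\alpha$ and its derivatives are $O(e^{\varepsilon|u|})$ for every $\varepsilon>0$.

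Let $\mathcal K$ be the fraction field of $\mathbb C\{t^{1/4}\}[\log t]$, where braces denote convergent series. Let $\mathcal K_0=\mathbb C(t^{1/4},\log t)$.

**Step 1: $H(t)$ and $H(t+2\pi i)$ belong to $\mathcal K$.** Except for $\lambda$, the functional equation gives $|D(s)|\le C^{1+|\operatorname{Re}s|}(1+|s|)^C$ for $\operatorname{Re}s\le-1/4$, at distance at least $1/4$ from the integers. Shifting the contour to the left expresses $H$ as the sum of the residues at the integers $\le2$. So $t^2H$ is a polynomial in $\log t$ with entire coefficients.

For $\lambda$, the functional equation gives
$$M(-s)=-\frac{\pi(2\pi)^{-s}\,\Gamma(1+2s)}{\Gamma(1+s)^2\sin(\pi s/2)}\sum b_nn^{-s},\qquad\sum b_nn^{-s}=\frac{\zeta(1+2s)}{\zeta(1+s)}.$$
Termwise Mellin inversion yields
$$H(t)=1+\sum_nb_n\Big[\Big(1+\frac{2it}{\pi n}\Big)^{-1/2}+\Big(1-\frac{2it}{\pi n}\Big)^{-1/2}-2\Big].$$
This has convergent expansions in $t$ at $0$ and in $(t-2\pi i)^{1/2}$ at $2\pi i$.

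**Step 2: if $\beta\in\mathbb C[u,\alpha,\alpha',\dots]$ decays exponentially as $u\to+\infty$, then $\beta=0$.**

We first recall a classical inequality. Let $\mathcal V$ be an $N$-dimensional space of exponential polynomials with imaginary exponents, closed under differentiation. Fix $u_0\in\mathbb R$ and $\eta>0$, and put $\|g\|^2=\int_0^\infty|g(u_0+x)|^2e^{-2\eta x}dx$. Integration by parts gives
$$2\operatorname{Re}\langle g',g\rangle=2\eta\|g\|^2-|g(u_0)|^2.$$
Sum this over an orthonormal basis. Since differentiation has imaginary trace, we obtain
$$|g(u_0)|^2\le2\eta N\|g\|^2\qquad(g\in\mathcal V).\tag{10}$$

Let $\beta$ be given by a polynomial of degree at most $\delta$, with $\delta\ge1$. Take $T$ large and $\varepsilon=T^{-2\delta-1}$. We use the formula
$$\log|\zeta(x+iy)|=\sum_{|\operatorname{Im}\rho-y|\le1}\log|x+iy-\rho|+O(\log(|y|+2))\qquad(\tfrac14\le x\le\tfrac34),$$
in which the sum over zeros has $O(\log(|y|+2))$ terms [Ti, 9.2, 9.6]. It gives
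$$|M(\sigma+\xi)|\le\exp\big(-\tfrac32|\xi|+C\log(|\xi|+2)\log T\big)$$
for $|\operatorname{Re}\xi|\le\varepsilon$, provided $\sigma+\xi$ is at distance at least $\varepsilon$ from $\sigma$ and from the zeros of the denominator.

Cut the strip $|\operatorname{Re}\xi|\le\varepsilon$ at heights $\pm T'$, with $T'\in[T,T+1]$ chosen to keep this distance. Let $\alpha_T$ be the sum of the residues between the cuts. For each fixed $j$ and all real $u$,
$$|\alpha^{(j)}-\alpha_T^{(j)}|\le e^{-T+\varepsilon|u|},\qquad|\alpha^{(j)}|+|u|\le e^{O(\log^2T)+\varepsilon|u|}.$$

Let $\beta_T$ be obtained from $\beta$ by replacing $\alpha$ with $\alpha_T$. Then $|\beta-\beta_T|\le e^{-T/2+\delta\varepsilon|u|}$. There are $O(T\log T)$ poles between the cuts, counted with multiplicity, so $\beta_T$ lies in a space $\mathcal V$ with $N\le T^{2\delta}$.

Take $\eta=2\delta\varepsilon$. Since $\beta$ is square-integrable on $[u_0,\infty)$, the norm $\|\beta_T\|$ stays bounded, while $\eta N\to0$. By (10), $\beta(u_0)=0$.

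**Step 3: descent of the equation.** Each monomial in $A,\partial_tA,\dots$ is a power of $t^{1/4}$ times an element $\beta_i\in\mathbb C[u,\alpha,\alpha',\dots]$. Given a linear relation among the $\beta_i$ over $\mathcal K$, clear denominators and take the lowest power of $t^{1/4}$. Its coefficient decays exponentially in $u$, so by Step 2 it is a relation over $\mathbb C[u]$. Thus monomials that are linearly dependent over $\mathcal K$ are already dependent over $\mathcal K_0$.

Suppose $f$ is DA. Then $A=f-H$ satisfies a differential equation over $\mathcal K$. The relations of least order, with respect to $\partial_t$, are the multiples of one irreducible polynomial $Q$. Normalize one of its top-degree coefficients to be $1$. By the previous paragraph, $Q$ has coefficients in $\mathcal K_0$.

**Step 4: periodicity.** Let a superscript $+$ denote the substitution $t\mapsto t+2\pi i$. Since $f^+=f$, we have $A^+=A+g$, where $g=H-H^+\in\mathcal K$. So $Q^+(Y+g)$ vanishes at $A$. It has the same order, degree and normalization as $Q$, and hence
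$$Q^+(Y+g)=Q(Y).$$

The top-degree coefficients are therefore periodic. They are constant, because an element of $\mathcal K_0$ has the same limit, finite or infinite, along every upward vertical line.

Now compare the coefficients of a monomial that occurs in a first partial derivative of the top-degree part. We get $Lg=R-R^+$, with $0\ne L\in\mathbb C[\partial_t]$ and $R\in\mathcal K_0$. Thus $LA+R$ is periodic. It has polynomial growth as $\operatorname{Re}t\to\infty$ in a period strip, so it is a constant plus $O(e^{-t})$. After one differentiation, we may assume $LA+R=O(e^{-t})$.

Let $\partial_t^j$ be the lowest derivative in $L$. We have $\partial_t^jA=t^{-\sigma-j}q_j(\partial_u)\alpha$, where the polynomial $q_j$ has only real roots. Since $\alpha$ and its derivatives grow subexponentially in $|u|$, so does $t^{\sigma+j}R$. It therefore equals a rational function of $u$ plus $O(t^{-1/8})$. Clearing denominators gives polynomials $r_1\ne0$ and $r_2$ with
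$$r_1(u)\,q_j(\partial_u)\alpha(u)=r_2(u)+O(e^{u/9})\qquad(u\to-\infty).$$

Apply the transform $\int_{-\infty}^0(\cdot)\,e^{-\xi u}du$. The transform of $\alpha$ is $-M(\sigma+\xi)$ plus a function holomorphic near the imaginary axis. So the transform of the left side has a pole at a nonzero imaginary point. The transform of the right side has none. This contradiction proves Theorem D. ∎
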